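\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\def\C{{\mathbb C}}
\def\D{{\mathbb D}}
\def\HH{{\mathcal H}}
\def\FF{{\mathcal F}}
\def\NN{{\mathcal N}}
\def\MM{{\mathcal M}}
\def\diam{\operatorname{diam}}
\def\ti{\tilde}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\de{\delta}
\def\ka{\kappa}
\def\la{\lambda}
\def\si{\sigma}
\def\om{\omega}
\def\vep{\varepsilon}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\begin{document}
\title{Strange attractors and hyperbolic maps\\ in the H\'enon family}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that most real H\'enon maps of small Jacobian, among them maps with strange attractors, are Lebesgue density points of hyperbolic maps in the complex H\'enon family.
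\end{abstract}

\section{Introduction}

Our setting is the complex H\'enon family
$$H_{c,b}(x,y)=(x^2+c-by,\;x),$$
where $c\in\C$ and the Jacobian $b\in\C$ is small and non-zero. As $b\to0$ it degenerates to the quadratic family $f_c(x)=x^2+c$. There, M.~Lyubich~\cite{Ly} and A.~Avila and C.~G.~Moreira~\cite{AM} showed that almost every $c\in[-2,1/4]$ is either hyperbolic, or Collet--Eckmann with polynomial recurrence of the critical point.

In two dimensions hyperbolicity is harder to come by. S.~Newhouse~\cite{Ne} found open sets of non-hyperbolic surface diffeomorphisms, and G.~Buzzard~\cite{Bu} did the same for polynomial automorphisms of $\C^2$ of large degree. M.~Benedicks and L.~Carleson~\cite{BC} proved that for small $b$ the real H\'enon map has a strange attractor for a set of $c$ of positive length. Physical SRB measures on such attractors were constructed by M.~Benedicks and L.-S.~Young~\cite{BY}, Q.~Wang and L.-S.~Young~\cite{WY} and P.~Berger~\cite{Be}. We ask whether these maps can be approximated by hyperbolic ones when complex parameters are allowed.

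Some terminology is needed. A H\'enon map is \emph{hyperbolic} if its Julia set is a hyperbolic set~\cite{BS1}. Let $\HH\subset\C^2$ be the open set of hyperbolic parameters $(c,b)$, and $\HH_0$ the open subset where there is no attracting cycle. Thus $\HH_0$ plays the role of the complement of the Mandelbrot set $\MM$. A parameter $c\in\MM$ is \emph{Collet--Eckmann} if $|Df_c^n(c)|$ grows exponentially, and \emph{slowly recurrent} if $\frac1n\log|f_c^n(0)|\to0$.

For $b=0$ the answer is known. The complement of $\MM$ has Lebesgue density one at Misiurewicz parameters, by J.~Rivera-Letelier~\cite{RL}, and at typical parameters for harmonic measure, by J.~Graczyk and G.~\'Swi\c{a}tek~\cite{GS}. M.~Aspenberg, M.~Bylund and W.~Cui proved this at slowly recurrent Collet--Eckmann parameters~\cite{ABC1} and then at all Collet--Eckmann parameters~\cite{ABC2}. In particular, almost every real quadratic map is a density point of complex hyperbolic maps.

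For $b\ne0$, the closest results we know concern maps at the edge of uniform hyperbolicity. J.~Palis and F.~Takens~\cite{PT} proved that hyperbolicity has full density in the unfolding of a first tangency of a thin horseshoe. E.~Bedford and J.~Smillie~\cite{BS2} described the maps on the boundary of the real horseshoe locus. In both cases the tangencies are not recurrent. As far as we know, no H\'enon map with a strange attractor was known to lie in the closure of $\HH$.

Our main result is the following.

\begin{Thm}\label{main}
For every $\vep>0$ there is $b_0>0$ with the following property. If $0<|b|<b_0$, then for all $c\in[-2,1/4]$ outside a set of length less than $\vep$, the parameter $(c,b)$ is a Lebesgue density point of $\HH$, both in $\C^2$ and in the line $\C\times\{b\}$.
\end{Thm}

The Jacobian is fixed here while the radius tends to zero, so this does not follow by perturbing the case $b=0$. By the main theorem of~\cite{Be}, for small real $b$ the real map has a physical SRB measure for a set of $c\in[-2,1/4]$ whose length is bounded below independently of $b$. Hence we obtain:

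\begin{Cor}
For every sufficiently small real $b\neq0$ there is a set of real $c$, of positive length, such that $H_{c,b}$ has a strange attractor in $\mathbb R^2$ with a physical SRB measure, and $(c,b)$ is a Lebesgue density point of $\HH$.
\end{Cor}

Theorem~\ref{main} is deduced from a local statement, which also gives a rate.

\begin{Thm}\label{local}
Let $c_0\in\MM$ be a slowly recurrent Collet--Eckmann parameter. There is $\nu>0$ such that, for every small $r>0$ and every $b\neq0$ small enough in terms of $r$, there is an open set $\NN_b\subset\C$ with the following properties.
\begin{enumerate}
\item[$(i)$] Every straight line meets $\NN_b$ in a set of length at most $r^{1+\nu}$.
\item[$(ii)$] If $c\in D(c_0,r)\setminus\NN_b$, then the complement of $\HH_0$ has relative measure $O(s^\nu)$ in the ball of radius $s\to0$ about $(c,b)$, both in $\C^2$ and in $\C\times\{b\}$.
\end{enumerate}
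\end{Thm}

\bigskip
\noindent\emph{Ideas of the proof.} We cut periodic orbits into \emph{branches} at their deep returns to the fold. Branches are described by implicit functions, as are the crossed mappings of J.~Hubbard and R.~Oberste-Vorth~\cite{HO} and the affine-like maps of J.~Palis and J.-C.~Yoccoz~\cite{PY}. We exclude parameters with central returns, in the spirit of Lyubich's principal nest. From~\cite{BC} we take the idea that a short piece of the past determines a fold very precisely, so that only a few folds matter at each scale. Unlike~\cite{BC}, we construct no critical set. Instead we compare two excluded parameters directly, and show that they are either very close or far apart. The same comparison bounds both length on the real line and area in small discs. Finally we prove that the branches have dimension less than two, uniformly over all generations. It follows that almost every remaining complex parameter is hyperbolic.

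\section{Preliminaries}

For $b=\be^2\neq0$ the map $H_{c,b}$ is linearly conjugate to
$$H_a(x,y)=(x^2+c-\be y,\;\be x),\qquad a=(c,\be),$$
and we use this form from now on. Orbits are written $z_t=(x_t,y_t)$. We fix $c_0$ as in Theorem~\ref{local}, put $f=f_{c_0}$, and let $J$ be its Julia set, which is also its filled Julia set.

\subsection{Shrinking, transversality and dimension}

We use three known consequences of the Collet--Eckmann condition.

\begin{enumerate}
\item[(F1)] There are $R\in(0,1/2)$ and $\la>1$ such that, for $x\in J$, all components of $f^{-j}(D(x,2R))$ have diameter at most $\la^{-j}$; see~\cite{PRS}.
\item[(F2)] The number $\al=\sum_{j\ge0}1/Df^j(c_0)$ is not zero; see~\cite{Av,Le}.
\item[(F3)] The Hausdorff dimension $h$ of $J$ lies in $[1,2)$; see~\cite{PR}. There is a measure $\mu$ such that, for each $\eta>0$, we have $s^{h+\eta}\le\mu(D(x,s))\le s^{h-\eta}$ for all $x\in J$ and all small $s$; see~\cite{LS,RLS}.
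\end{enumerate}
By (F3), a $1/D$-separated subset of $J$ in a disc of radius $s\in[1/D,1]$ has at most $C_\eta s^hD^{h+2\eta}$ points.

\subsection{Scales}

Fix an integer $K\ge400$ with $K(2-h)\ge2$. For small $\rho_0>0$ put
$$\rho_n=\rho_0^{K^n},\quad \theta_n=\frac{\rho_{n+1}}{\rho_n},\quad \tau_n=\rho_{n+1}^3,\quad r_n=\rho_n\tau_n^2,\quad \vep_n=\tau_{n+1}^4 .$$
Then let $\be_0>0$ be sufficiently small in terms of $\rho_0$. Constants $C$ depend only on $c_0$, and $o(1)$ denotes a quantity that tends to zero with $\rho_0$, uniformly in $n$.

Parameters are measured in the norm $|a|=\max(|c|,r_0|\be|/\be_0)$, whose balls are denoted by $P(a,s)$. Put $a_0=(c_0,0)$ and $\Omega=P(a_0,\rho_0r_0)$. All parameters below lie in $P(a_0,2r_0)$, so $|\be|<2\be_0$.

On a periodic orbit, $X=\max|x_t|$ satisfies $X^2\le|c|+(1+|b|)X$. So $X<2.1$ and $|x_{t+1}-f(x_t)|\le3r_0$. Since points outside $J$ escape under $f$, all $x_t$ lie within $R/2$ of $J$.

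\subsection{Free periods}

We write $\rho=\rho_0$, $\tau=\tau_0$ and $\ka=\rho^{1/10}$.

\begin{Lem}\label{free}
After decreasing $\la>1$, the following holds for every $f$-orbit $x_0,\dots,x_j$ within $R$ of $J$ such that $|x_i|\ge\tau/4$ for $i<j$.
\begin{enumerate}
\item[$(i)$] $|Df^j(x_0)|\ge C^{-1}\ka\tau\la^j/\max(\tau,|x_0-c_0|^{1/2})$.
\item[$(ii)$] If $|x_j|\le2\rho$, the pull-backs of $D(x_j,\ka)$ to $x_0,\dots,x_{j-1}$ omit $0$.
\item[$(iii)$] If $|x_0-c_0|\le4\tau^2$, then $|Df^j(x_0)|\ge C^{-1}\la^j$. If moreover $|x_j|\le2\rho$, then $|Df^j(x_0)|\ge C^{-1}\ka^2\tau^{-2}$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $W_i\ni x_i$ be the pull-back of $D(x_j,\ka)$. If $0\in W_i$ with $i<j$, then $j-i\le C\log(1/\tau)$ by (F1). For this many steps the orbit of $c_0$ stays at distance $\tau^{o(1)}$ from $0$, by slow recurrence. As $\ka$ is a fixed power of $\tau$, this proves $(ii)$.

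In general, if $0\in W_i$, then $D(x_j,\ka)$ meets $J$, and its first $C^{-1}\log(1/\ka)$ images have diameter less than $R$. So $\diam W_i\le\ka^{1/C}$ by (F1), and slow recurrence shows that no earlier pull-back contains $0$. Apply the Koebe one-quarter theorem before and after this single critical step, at which the derivative is at least $\tau/2$. We get
\begin{equation}\label{crude}
|Df^j(x_0)|\ge C^{-1}\ka\tau\la^j ,
\end{equation}
and the factor $\tau$ can be omitted if $|x_j|\le2\rho$. Only $x_j$ needs to be close to $J$ for this.

For $(iii)$, let $i_0\le C\log(1/\tau)$ be the first time with $|Df^{i_0}(c_0)|\ge\ka\tau^{-2}$. By induction and slow recurrence, $|x_i-f^i(c_0)|\le8\tau^2|Df^i(c_0)|\le C\ka$ and $Df^i(x_0)=(1+o(1))Df^i(c_0)$ for $i\le i_0$. In particular, $|x_j|\le2\rho$ forces $j>i_0$. Now apply~\eqref{crude} from time $i_0$ on.

Finally, $(i)$ follows from $(iii)$ if $|x_0-c_0|\le4\tau^2$. Otherwise apply~\eqref{crude} to a preimage of $x_0$.
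\end{proof}

\begin{Lem}[Shadowing]\label{shadow}
Let $z_0,\dots,z_\ell$ be a piece of a periodic orbit of $H_a$, $a\in\Omega$, with $|x_i|\ge\tau$ for $i<\ell$. There is an $f$-orbit $x_0',\dots,x_\ell'=x_\ell$ with
\begin{equation}\label{sh}
|x_i'-x_i|\le\rho^{2/3}\tau\max(\tau,|x_i'-c_0|^{1/2}).
\end{equation}
If $DH_a^i(z_0)(1,0)=(u_i,\be u_{i-1})$, then $u_{i+1}/u_i=2x_i'(1+O(\rho^{1/2}))$.
\end{Lem}

\begin{proof}
Going backwards, let $x_i'$ be the preimage of $x_{i+1}'$ closest to $x_i$. Then $|x_i+x_i'|\ge\max(\tau,|x_{i+1}'-c_0|^{1/2})$. So~\eqref{sh} at $i+1$ gives $|x_i'-x_i|\le2\rho^{2/3}\tau$, and Lemma~\ref{free}$(i)$ applies from $x_i'$. Since
$$|x_i'-x_i|\le3r_0\sum_{j=i}^{\ell-1}\prod_{l=i}^j|x_l+x_l'|^{-1}\le3r_0\sum_{j=1}^{\ell-i}\frac{(1+\rho^{1/2})^j}{|Df^j(x_i')|},$$
we obtain~\eqref{sh} at $i$. The last claim follows by induction from $u_{i+1}=2x_iu_i-bu_{i-1}$, with $u_{-1}=0$.
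\end{proof}

\section{Branches, start-up and concatenation}

\subsection{Charts and returns}

\begin{Def}
Let $z_0,\dots,z_\ell$ be a piece of a periodic orbit of $H_{a_*}$, $a_*\in\Omega$. An \emph{$n$-chart} for it is a holomorphic function $A$ on $D(x_\ell,\rho_n)\times\D\times P(a_*,r_n)$, with $A(x_\ell,y_0,a_*)=x_0$, such that
$$H_a^\ell(A(x,y,a),y)=(x,B(x,y,a))$$
for some function $B$, and all first coordinates along these orbits have modulus less than $3$.
\end{Def}

We call $\ell$ the \emph{length} and $E=|A_x(x_\ell,y_0,a_*)|^{-1}$ the \emph{expansion}. Writing $w=(y,a)$, we call $\si(w)=A(x_\ell,w)$ the \emph{leaf}. We say that $w$ is \emph{near} the piece if $|y-y_0|<\rho_n^2$ and $|a-a_*|<\rho_n^2r_n$. The \emph{core} is the set of $(x,w)$ with $w$ near the piece and $|x-x_\ell|<\rho_n^2$.

For each $w$, the function $A(\cdot,w)$ is an inverse branch of the first coordinate of $H_a^\ell(\cdot,y)$, so it is univalent. All our $n$-charts will have $E\ge1/\rho_n$. Harnack's inequality for $\log(C/(\rho_n|A_x|))$ then shows that on the core
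\begin{equation}\label{harnack}
|A_x|=E^{-1+O(\rho_n)},\qquad\text{hence}\qquad|A_x|\le2\max(1/E,\tau_{n+1}^2).
\end{equation}

A piece with an $n$-chart is called \emph{$n$-regular} if
\begin{enumerate}
\item[(R1)] $E\ge\rho_n\tau_n^{-2}$ and $\log E\ge3^{-n}\chi\ell$;
\item[(R2)] on the core, $|B_{xx}|$, $|\partial_aB|$ and $|\partial_a(A-(1-\al)c)|$ are at most $\iota+\sum_{j=1}^n\rho_j$.
\end{enumerate}
The constants $\chi=\chi(c_0)>0$ and $\iota=o(1)$ come from Section~\ref{startup}. Since $7^\ell\ge E$, a regular piece has $\ell\ge\log(1/\rho_n)$. Comparing Jacobians gives $B_y=b^\ell A_x$. As $\be_0$ is small, it follows that
\begin{equation}\label{thin}
|B_y|\le\vep_n\qquad\text{whenever }|x-x_\ell|<\rho_n/2 .
\end{equation}

We now define parameter sets $\Omega=G_0\supset G_1\supset\cdots$ and, for each periodic orbit of $H_a$ with $a\in G_n$, a periodic set of times $T_n\subset\mathbb Z$. We start with $T_0=\{t:|x_t|<\tau_0\}$. The elements of $T_n$ are the \emph{$n$-returns}. If $t<t'$ are consecutive $n$-returns, the piece $z_{t+1},\dots,z_{t'}$ is an \emph{$n$-branch}.

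Suppose that all $n$-branches are $n$-regular. At an $n$-return $t$, let $B$ belong to the incoming branch, and let $A^+$ and $E^+$ be the chart and expansion of the outgoing one. Orbits from the two charts fit together exactly when the \emph{fold function}
$$\psi(x,y,x^+,a)=x^2+c-\be B(x,y,a)-A^+(x^+,\be x,a)$$
vanishes. If $(x,y,a)$ is in the incoming core and $|x^+-x_{t'}|<\rho_n^2$, then $(x^+,\be x,a)$ is in the outgoing core. There (R2) and Cauchy's estimates give
\begin{equation}\label{fold}
\psi_{xx}=2+o(1),\qquad\partial_a(\psi-\al c)=o(1).
\end{equation}
The \emph{depth} $\de$ of the return is the value of $|\psi_x|$ on the given orbit.

\begin{Def}
The set $G_{n+1}$ consists of those $a\in G_n$ for which every $n$-return of every periodic orbit satisfies
\begin{equation}\label{good}
E^+\max(\de,\tau_{n+1})^2\ge\theta_n .
\end{equation}
For such $a$, let $T_{n+1}$ be the set of $n$-returns of depth less than $\tau_{n+1}$. Put $G=\bigcap_nG_n$.
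\end{Def}

The rest of this section proves the next statement, which justifies the induction.

\begin{Prop}\label{regular}
If $a\in G_n$, all $n$-branches are $n$-regular and all $n$-returns have depth at most $3\tau_n$.
\end{Prop}

We use the following standard fact twice. A holomorphic map of a polydisc into a compact subset of itself has a unique fixed point, and this point depends holomorphically on parameters.

\subsection{Start-up}\label{startup}

Let $z_0,\dots,z_\ell$ be a $0$-branch. Then $|x_0-c_0|\le2\tau^2$, so the orbit of Lemma~\ref{shadow} has $|x_0'-c_0|\le3\tau^2$. Let $x_i'(x)$ be the pull-back of $x\in D(0,2\rho)$ along it. By Lemma~\ref{free} and the Koebe distortion theorem, $x_i'(x)=x_i'(1+O(\rho/\ka))$ for $i<\ell$, and $|x_0'(x)-c_0|\le4\tau^2$.

Let $(y,a)\in\D\times P(a_0,2r_0)$. The numbers $x_i'(x)+\zeta_i$, with $\zeta_\ell=0$, are the first coordinates of an orbit of $H_a$ starting at height $y$ if and only if
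$$\zeta_i=-\sum_{j=i}^{\ell-1}\frac{c-c_0-\be Y_j}{\prod_{l=i}^j(2x_l'(x)+\zeta_l)},\qquad Y_0=y,\quad Y_j=\be(x_{j-1}'(x)+\zeta_{j-1}).$$
On the polydisc $|\zeta_i|<\rho^{1/2}\tau$ the right hand side is $O(\rho\tau/\ka)$, by Lemma~\ref{free}$(i)$. The fixed point gives a chart $A=x_0'(x)+\zeta_0$. It is defined on $D(0,2\rho)\times\D\times P(a_0,2r_0)$, and its orbits omit the line $x=0$ before time $\ell$.

By Lemma~\ref{free}$(iii)$ and dominated convergence, $\zeta_0=(1-\al)(c-c_0)+o(r_0)$. Also $|B|\le6\be_0$. So (R2) follows from Cauchy's estimates. By Lemmas~\ref{shadow} and~\ref{free}$(iii)$ we have $E\ge|Df^\ell(x_0')|^{1-o(1)}$, and (R1) follows. Finally $\psi_x=2x-\be B_x-\be A_y^+$, so depths are at most $3\tau_0$.

\subsection{Concatenation}

Assume that Proposition~\ref{regular} holds for $n$.

\begin{Lem}\label{chain}
Let $a_*\in G_{n+1}$ and let $I_1,\dots,I_q$ be consecutive $n$-branches, with expansions $E_i$. Suppose that for $i<q$ the return at the end of $I_i$ has depth $\de_i\ge\tau_{n+1}$. Let $x_i^*$ be the first coordinate at the end of $I_i$.
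\begin{enumerate}
\item[$(i)$] The concatenation has an $(n+1)$-chart. Its orbits run through the charts of the $I_i$, and for $i<q$ their first coordinates at the end of $I_i$ are within $4\rho_n\de_i$ of $x_i^*$. They are the only such orbits for which these coordinates lie in the discs $D_i=D(x_i^*,10\rho_n\de_i)$.
\item[$(ii)$] Let $u_i$ be the first coordinate of the image of the vector $(1,0)$ at the end of $I_i$. Then $|u_{i+1}/u_i|=(1+o(1))\de_iE_{i+1}$, and $\de_iE_{i+1}\ge4E_{i+1}^{1/3}$.
\end{enumerate}
\end{Lem}

\begin{proof}
Given $(\xi_q,y,a)\in D(x_q^*,\rho_{n+1})\times\D\times P(a_*,r_{n+1})$, we have to solve
$$\psi_i(\xi_i,Y_i,\xi_{i+1},a)=0\quad(i<q),\qquad Y_1=y,\quad Y_i=\be\xi_{i-1},$$
with $\xi_i\in D_i$. By~\eqref{good}, $\de_i^2E_{i+1}\ge\theta_n$. Moving the last three arguments away from their values on the given orbit changes $\psi_i$ by at most
$$\vep_n+2\rho_{n+1}\max(1/E_{i+1},\tau_{n+1}^2)+Cr_{n+1}\le3\rho_n\de_i^2,$$
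by~\eqref{harnack}--\eqref{fold}. By Rouch\'e's theorem, $\psi_i(\cdot,Y_i,\xi_{i+1},a)$ has exactly one zero in $D_i$, and it lies within $4\rho_n\de_i$ of $x_i^*$. These zeros define a self-map of $\prod D_i$. Its fixed point proves $(i)$, with $A=A_1(\xi_1,y,a)$ and $B=B_q(\xi_q,Y_q,a)$.

Differentiating the equations along the given orbit gives $(A_{i+1})_xu_{i+1}=(\psi_i)_xu_i+O(\vep_n|u_{i-1}|)$, where $u_0=0$. By (R1), $\de_iE_{i+1}\ge(\theta_nE_{i+1})^{1/2}\ge4E_{i+1}^{1/3}$. So $(ii)$ follows by induction on $i$.
\end{proof}

An $(n+1)$-branch is such a concatenation, and $E_1\ge\theta_n\tau_{n+1}^{-2}$ by~\eqref{good}. With Lemma~\ref{chain}$(ii)$ this gives (R1). By~\eqref{thin}, $B$ is within $2\vep_n$ of the function $B_q$ with its second argument frozen. On the new core,
$$|\partial_aA-\partial_aA_1|=|(A_1)_x|\,|\partial_a\xi_1|\le\frac{2\tau_{n+1}^2}{\theta_n}\cdot\frac{C\rho_n\tau_n}{r_{n+1}}\le\rho_{n+1}.$$
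Together with Cauchy's estimates for $B$, this gives (R2). In the same way, passing from $n$-branches to $(n+1)$-branches changes $B_x$ by at most $C\vep_n/\rho_{n+1}$ and $A_y$ by at most $C/E_1$. So an $(n+1)$-return has depth at most $3\tau_{n+1}$. Proposition~\ref{regular} is proved.

\section{Parameter exclusion}

\subsection{Comparing two returns}

Throughout, a tilde marks objects that belong to a second orbit, possibly of another parameter.

\begin{Lem}\label{leaves}
Let two $n$-branches have expansions at least $D$, and let $w,w'$ be near both. Then
$$|\si-\ti\si|(w')\le C\max\big(|\si-\ti\si|(w),1/D\big)^{1-C\rho_n}.$$
\end{Lem}

\begin{proof}
Let $U$ be the polydisc about $w$ with radii $\rho_n/100$ and $\rho_nr_n/100$. If $\si-\ti\si$ has no zero in $U$, apply Harnack's inequality to $\log(6/|\si-\ti\si|)$. Otherwise assume $\ell\le\ti\ell$, and let $k(y,a)$ be the first coordinate of $H_a^\ell(\ti\si(y,a),y)$. This function is bounded by $3$ and equals $x_\ell$ at the zero. By the Schwarz lemma, $|k-x_\ell|<\rho_n/4$ on $U$. Hence $\ti\si=A(k,\cdot)$ on $U$, and the claim follows from~\eqref{harnack} and the Koebe distortion theorem.
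\end{proof}

Put $m=\lfloor\frac1{10}\log(1/\rho_n)\rfloor$, and fix grids of mesh $\rho_n^6$ in $\C^2$ and in $\C$. The \emph{type} of an $n$-return $t$ is the pair of cells containing $z_{t-m}$ and $x_t$. There are at most $\rho_n^{-37}$ types.

\begin{Lem}[Main comparison lemma]\label{two}
Consider two $n$-returns of the same type, both written at time $t$, whose parameters satisfy $\Delta=|a-\ti a|\le\rho_n^5r_n$. Let $\tau_{n+1}\le\de\le6\tau_n$. Suppose that both depths are at most $\de$ and both outgoing expansions are at least $\theta_n/\de^2$. Then
\begin{equation}\label{close}
|x_t-\ti x_t|\le C(\de+\Delta^{3/4}),
\end{equation}
and the outgoing leaves satisfy
\begin{equation}\label{speed}
(\si-\ti\si)(y_{t+1},a)=\al(c-\ti c)+o(\Delta)+O(\de^2).
\end{equation}
\end{Lem}

\begin{proof}
We evaluate all charts at the parameter $a$, and the incoming charts at their own initial heights. Write $B(x)$ and $\ti B(x)$ for the resulting functions. We first show that
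\begin{equation}\label{past}
|B-\ti B|\le\vep_n\quad\text{on }D(x_t,\rho_n^5).
\end{equation}
Let $v(x)$ be the point $m$ steps before $(x,B(x))$ in the incoming chart, and define $\ti v(x)$ likewise. By Cauchy's estimates, both are within $C\rho_n^4$ of $z_{t-m}$, and $|v'|\le C/\rho_n$. Let $F$ be the first coordinate of $H_a^m$. Since $F(v(x))=x$, we have $|dF|\ge\rho_n/C$ at $v(x)$. On the ball of radius $\rho_n^3$ about $z_{t-m}$ the second derivatives of $F$ are at most $1/\rho_n$, by the choice of $m$. So $dF$ is almost constant there, and $v(x)$ and $\ti v(x)$ are joined by a short path in the level set $F=x$. Vectors tangent to this set are multiplied in length by $|b|^m/|dF|\le\vep_n$ under $DH_a^m$. This proves~\eqref{past}.

Put $s=|x_t-\ti x_t|\le2\rho_n^6$ and $\phi(x)=x^2+c-\be B(x)-\si(\be x,a)$, and define $\ti\phi$ using $\ti B$ and $\ti\si$. Then $\phi(x_t)=0$ and $|\phi'(x_t)|\le\de$. By~\eqref{fold} and Cauchy's estimates,
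\begin{align*}
\ti\phi(x_t)&=\al(c-\ti c)+o(\Delta)+O(\de^2+s^2),\\
\ti\phi'(x_t)&=(2+o(1))(x_t-\ti x_t)+O(\de+\Delta/\rho_n^2).
\end{align*}
By~\eqref{past}, $\ti\phi(x)-\phi(x)=(\si-\ti\si)(\be x,a)+O(\vep_n)$. The first line therefore gives~\eqref{speed} with an extra error $O(s^2)$.

Let $d=\Delta+s^2+\de^2/\theta_n\le C\rho_n^{12}$. By Lemma~\ref{leaves} and Cauchy's estimates, $|\partial_y(\si-\ti\si)|\le C\rho_n^{-2}d^{1-C\rho_n}\le d^{3/4}$ at $(y_{t+1},a)$. The second line now gives
$$s\le C(\de+\Delta/\rho_n^2+d^{3/4})\le C(\de+\Delta^{3/4}+s^{3/2}).$$
This proves~\eqref{close}, and hence $s^2=O(\de^2)+o(\Delta)$.
\end{proof}

\subsection{The excluded parameters}

\begin{Prop}\label{sparse}
The set $G_n\setminus G_{n+1}$ is a union of at most $\rho_n^{-39}$ sets $X$. Each has a scale $L\in[\tau_{n+1}^2/\theta_n,\,2\tau_n^2/\rho_n]$ such that, for $a,\ti a\in X$,
$$|a-\ti a|\le\rho_n^8L\quad\Longrightarrow\quad|c-\ti c|\le C\theta_nL+\frac{r_0}{\be_0}|\be-\ti\be| .$$
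\end{Prop}

\begin{proof}
For each excluded parameter choose a return $t$ that violates~\eqref{good}, and let $t'$ be the next $n$-return. Record the type of $t$, the power of two $L$ with $1\le LE^+<2$, and the length $\ell$ of the outgoing branch. If $n\ge1$, record also the type of $t'$ as an $(n-1)$-return. By (R1) and the failure of~\eqref{good}, $L$ lies in the stated range and $\ell\le C3^n\log(1/\rho_n)$. So there are at most $\rho_n^{-39}$ records. Let $X$ be the set of parameters with a given record.

Let $a,\ti a\in X$ with $\Delta\le\rho_n^8L$. Lemma~\ref{two} applies with $\de^2=\theta_nL$. At $w=(y_{t+1},a)$ it gives $|\si-\ti\si|\le C\rho_n^8L$. By Koebe's theorems, $\ti\si(w)=A^+(x,w)$ for some $x$ in the core, and $|\si-\ti\si|(w)\le CL|x-x_{t'}|$. The two branches have the same length, so $x=\ti x_{t'}$.

Next, $|x_{t'}-\ti x_{t'}|\le C\tau_n$. This is clear for $n=0$. For $n\ge1$ it is~\eqref{close} at level $n-1$ with $\de=\tau_n$, which applies since $a,\ti a\in G_n$. Thus $|\si-\ti\si|(w)\le C\tau_nL$. Now~\eqref{speed} and (F2) give $|c-\ti c|\le C\theta_nL+o(\Delta)$.
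\end{proof}

\begin{Cor}\label{density}
Let $\nu=1/(6K^2)$. There is an open set $\NN\subset\C^2$ with the following properties in each slice $\be=\mathrm{const}$.
\begin{enumerate}
\item[$(i)$] Every straight line meets $\NN$ in length at most $\rho_0^2r_0$.
\item[$(ii)$] If $a\in\Omega\setminus\NN$ and $P(a,s)\subset\Omega$, the slice of $P(a,s)\setminus G$ has outer area at most $Cs^{2+\nu}$.
\end{enumerate}
\end{Cor}

\begin{proof}
Let $\NN$ be the union, over all $n$ and $X$, of the $\theta_n^{1/2}L$-neighbourhoods of $X$. In a slice of one such neighbourhood, two points within $\rho_n^8L/2$ of each other are within $C\theta_n^{1/2}L$. So the length in $(i)$ is at most $\rho_0r_0\sum_nC\theta_n^{1/2}\rho_n^{-47}\le\rho_0^2r_0$.

In $(ii)$, a set $X$ can meet $P(a,s)$ only if $s\ge\theta_n^{1/2}L$. Then $s\ge\tau_{n+1}^2$, that is, $\rho_n\le s^\nu$. In each slice the relative area of $X$ is at most $C(\theta_nL)^2/\min(s,\rho_n^8L)^2\le C\theta_n$. Since $\theta_n\rho_n^{-39}\le\rho_n$, summing over $X$ and $n$ gives $Cs^\nu$.
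\end{proof}

\section{After exclusion}

It remains to show that almost every parameter in $G$ is hyperbolic. This rests on a covering estimate whose exponent stays away from $2$ as $n\to\infty$. Each return gives an orbit new choices. The cost of these is outweighed by the fact that returns of one type lie in one very small disc.

\begin{Prop}\label{count}
There are exponents $p_n\in[1,(h+2)/2]$ and $\ga_n\in[1/8,1/4]$ with the following property. Let $\FF$ be a family of $n$-branches, with parameters in $G_n$ and expansions at least $D>1$, and let $w$ be near all of them. If the values $\si(w)$ lie in a disc of radius $s\in[1/D,1]$, then they can be covered by at most
$$\rho_n^{-7}s^{p_n-\ga_n}D^{p_n}$$
discs of radius $1/D$.
\end{Prop}

\begin{proof}
Put $\eta_n=2^{-n}\eta_0$. We shall obtain $p_0=h+C\eta_0$ and $\ga_0=1/8$, and in passing from $n$ to $n+1$ both exponents will increase by the same amount $C\eta_n$. So they stay in the stated ranges if $\eta_0=\eta_0(c_0)$ is small. Since $\rho_0$ is chosen after $\eta_0$, all errors $C\rho_n$ in exponents are much smaller than $\eta_n$.

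\medskip
\noindent\emph{The case $n=0$.} Consider the functions $\si^0=A(0,\cdot)$ on $\D\times P(a_0,2r_0)$. If two of them agree at a point, the branches have the same length, because orbits in a chart omit $x=0$ before the end. The two functions then coincide. For distinct functions, Harnack's inequality shows that their distances at $w$ and at $(0,a_0)$ agree up to constants and an exponent $1\pm\eta_0$. The values at $(0,a_0)$ are iterated preimages of $0$ under $f$, so they lie in $J$. Also $|\si-\si^0|(w)\le D^{-1+\eta_0}$ by~\eqref{harnack}. Hence (F3) gives a covering by $Cs^hD^{h+C\eta_0}$ discs.

\medskip
\noindent\emph{Notation for the induction step.} Assume the claim for $n$, and drop the index from $p_n,\ga_n,\eta_n$. Let $\FF$ be a family of $(n+1)$-branches, and $w=(y,a)$. The parameters involved differ by less than $r_{n+1}$, so the term $\Delta^{3/4}$ in~\eqref{close} can be ignored.

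Each member of $\FF$ is a concatenation $I_1,\dots,I_q$ as in Lemma~\ref{chain}. Let $\si_i$ be the leaf of $I_i$. Round $E_i$ down and $\de_i$ up to powers of two, keeping their names, and put
$$\de_0=e_0=1,\qquad g_i=\de_{i-1}E_i,\qquad e_i=g_1\cdots g_i .$$
Then $g_i\ge E_i^{1/3}\ge1/\rho_{n+1}$ and $g_1\tau_{n+1}\ge1/\rho_{n+1}$. Let $\Phi_i(x)$ be the chart of $I_1,\dots,I_i$ evaluated at $(x,w)$. By Lemma~\ref{chain} and~\eqref{harnack},
\begin{equation}\label{Phi}
e_i^{-1-\eta}\le|\Phi_i'|\le e_i^{-1+\eta}\quad\text{on }D(x_i^*,\rho_{n+1}^2).
\end{equation}
Let $\xi_i$ be the first coordinate, at the end of $I_i$, of the $H_a$-orbit of $(\si(w),y)$. Thus $\Phi_i(\xi_i)=\si(w)$. The member \emph{stops} at the last index $i$ with $e_i<D^{1-\eta}$. This index is less than $q$, since $e_q^{1+\eta}\ge D$.

We sort $\FF$ into a tree of groups. The only $0$-group is $\FF$. Those members of an $i$-group that do not stop at $i$ will be divided into $(i+1)$-groups. For $i\ge1$, the members of an $i$-group will share the numbers $\de_{l-1},E_l$ for $l\le i$, the type of the return at the end of $I_i$, and the length and inverse branch $\Phi_i$ of $I_1,\dots,I_i$. Put $R_0=sD^\eta$ and $\om_0=R_0^{p-\ga}$, and for $i\ge1$
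$$R_i=\min(\tau_n,R_0e_i),\qquad\om_i=R_i^{p-\ga}\max(R_i,\tau_{n+1})^{-\ga}.$$

\medskip
\noindent\emph{Step 1: the next leaves.} Let $i\ge1$, and take the members of an $i$-group with a given value $\de_i=\de$. By~\eqref{close} and~\eqref{Phi}, their points $\xi_i$ lie in a disc of radius $C\min(\de,R_i)$. Divide them into $C\rho_n^{-2}$ \emph{portions}, in each of which $\xi_i$ varies by at most $\rho_n\de$.

At the end of $I_i$ all these orbits lie on one graph, because $\Phi_i$ is shared. On this graph the fold function of a member, with $x^+=\xi_{i+1}$, vanishes at $\xi_i$. By the proof of Lemma~\ref{chain}, its derivative on $D_i$ is comparable to $\de$. So for two members of a portion, and $w'=(\be\xi_i,a)$,
\begin{equation}\label{linear}
C^{-1}\de|\xi_i-\ti\xi_i|\le|A_{i+1}(\xi_{i+1},w')-\ti A_{i+1}(\ti\xi_{i+1},w')|\le C\de|\xi_i-\ti\xi_i| .
\end{equation}
By~\eqref{harnack}, $A_{i+1}(\xi_{i+1},w')$ is within $E_{i+1}^{-1+\eta}$ of $\si_{i+1}(w')$.

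Fix $w'$ using one member, and let $E\ge1$. For the members of the portion with $E_{i+1}\ge E$, the values $\si_{i+1}(w')$ lie in a disc of radius $Cu+E^{-1+\eta}$, where $u=\de\min(\de,R_i)$. For $i=0$ the same holds with a single portion, $u=s$ and $w'=w$. Put $g=\de E$. Then $uE\le R_ig$ and $u^{p-\ga}E^p\le\om_ig^p$, and $\om_ig^p\ge1$ if $R_ig>1$. By the induction hypothesis, these values can be covered by $CE^{2\eta}N$ discs of radius $1/E$, where
$$N=\begin{cases}1&\text{if }R_ig\le1,\\ \rho_n^{-7}\om_ig^p&\text{if }R_ig>1.\end{cases}$$

\medskip
\noindent\emph{Step 2: members that continue.} Fix also $E_{i+1}=E$, and refine the covering to discs of radius $\rho_n^2E^{-1-2\eta}$. An $(i+1)$-group consists of the members with the same portion, the same disc, the same length of $I_{i+1}$, and the same type of return at the end of $I_{i+1}$.

For two such members, Koebe's theorems show that $A_{i+1}$ and $\ti A_{i+1}$ are the same inverse branch, as in the proof of Proposition~\ref{sparse}. Moreover $\ti\xi_i\in D_i$, and $|\xi_{i+1}-\ti\xi_{i+1}|\le C\tau_n$ by~\eqref{close}. The uniqueness in Lemma~\ref{chain}$(i)$ now shows that $\Phi_{i+1}$ is shared, as required.

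By (R1) there are at most $E^\eta$ possible lengths. So, for given $\de$ and $E$, we have formed at most $\rho_n^{-44}E^{C\eta}N$ groups. We claim that
\begin{equation}\label{gain}
N\om_{i+1}g^{-p}\le\rho_{n+1}^{1/8}\,\om_i .
\end{equation}
If $R_ig>1$, this holds because $\om_{i+1}\le\tau_n^{p-2\ga}\le\rho_{n+1}^{3/2}$. Otherwise $N=1$. In that case use $\om_{i+1}\le g^{p-\ga}\om_i$ for $i\ge1$, and $\om_1\le g^p(g\tau_{n+1})^{-\ga}\om_0$.

Now sum over $\de$ and $E$. We have $E\le g^3$, $\sum_{\de,E}E^{-\eta}\le1/\rho_n$ and $\rho_n^{-45}\rho_{n+1}^{1/8}\le1/2$. So~\eqref{gain} gives, by induction on $i$,
\begin{equation}\label{sum}
\sum_{i\text{-groups}}\om_i\,e_i^{-p-C\eta}\le2^{-i}\om_0 .
\end{equation}

\medskip
\noindent\emph{Step 3: members that stop.} For the members of a portion that stop at $i$, use Step~1 with $E=D^{1-\eta}/(\de e_i)\in[1,D]$. Take two members whose next leaves lie in the same disc. By Lemma~\ref{leaves}, \eqref{linear} and~\eqref{Phi}, their values $\si(w)$ differ by at most $CD^{-1+3\eta}$. For $i=0$ this is immediate. Since $\om_i(D/e_i)^p\ge\tau_n^2$, in both cases of Step~1 we have $N\le\rho_n^{-7}\tau_n^{-2}\om_i(D/e_i)^p$.

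Hence the members of an $i$-group that stop at $i$ are covered by $\frac12\rho_{n+1}^{-7}D^{C\eta}\om_i(D/e_i)^p$ discs of radius $1/D$. By~\eqref{sum}, and since $e_i<D$, the whole family is covered by $\rho_{n+1}^{-7}s^{p-\ga}D^{p+C\eta}$ such discs.
\end{proof}

\section{Hyperbolic maps}

Let $S_n$ be the set of $a\in G$ for which some periodic orbit has $T_{n+1}\neq\emptyset$.

\begin{Lem}\label{null}
In each slice $\be=\mathrm{const}$, the outer area of $S_n$ tends to zero as $n\to\infty$.
\end{Lem}

\begin{proof}
Put $s=\rho_n^6r_n$ and $D=\theta_n\tau_{n+1}^{-2}$. For each $a\in S_n$ choose an $n$-return of depth less than $\tau_{n+1}$. By~\eqref{good}, its outgoing expansion is at least $D$. Consider the parameters in a disc of radius $s$ of the slice whose chosen return has a given type. Lemma~\ref{two} applies to any two of them, with $\de=\tau_{n+1}$.

Let $w=(y_{t+1},a)$ come from one of these returns. By~\eqref{speed}, the values $\si(w)$ of all the outgoing leaves lie in a disc of radius $Cs$. Cover them using Proposition~\ref{count}. If two values lie in the same disc of radius $1/D$, then $|c-\ti c|\le C/D$, by Lemma~\ref{leaves} and~\eqref{speed}. Summing over types, the relative area of $S_n$ in the disc is at most
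$$C\rho_n^{-44}s^{-\ga_n}(sD)^{p_n-2}\le C\rho_n^{-44-2K+5K}.$$
Here we used $s^{-1/4}\le\rho_n^{-2K}$, $sD\ge\rho_n^{-5K^2}$ and $2-p_n\ge1/K$.
\end{proof}

\begin{Lem}\label{hyp}
If $a\in G\setminus S_n$ for some $n$ and $\be\neq0$, then $H_a$ is hyperbolic and has no attracting cycle.
\end{Lem}

\begin{proof}
In this proof constants may depend on $a$ and $n$. For a piece of orbit put $v_i=DH_a^i(z_0)(1,0)$. Call a class of pieces \emph{expanding} if there are $C$ and $\chi'>0$ such that $|v_j|\ge C^{-1}e^{\chi'(j-i)}|v_i|$ for all its pieces and all $i\le j$. By Lemmas~\ref{free}$(i)$ and~\ref{shadow}, the pieces with no $0$-return before their last point form an expanding class. It contains the $0$-branches.

Suppose that the $l$-branches form an expanding class, where $l\le n$. Consider a concatenation of $l$-branches as in Lemma~\ref{chain}. At the start of $I_{i+1}$ its vector has the form
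$$u_i\big(\de'(1,0)+\be((A_{i+1})_y,1)\big),\qquad|\de'|=(1+o(1))\de_i\ge\tau_{l+1}/2 .$$
Along $I_{i+1}$ the images of $(1,0)$ grow exponentially. Those of $((A_{i+1})_y,1)$ stay bounded, by Cauchy's estimates. So, after a bounded number of steps, the vector is comparable in length to $|u_i|$ times the image of $(1,0)$. This also holds during those first steps, since $DH_a$ has a bounded inverse. By Lemma~\ref{chain}$(ii)$ and (R1), $|u_{i+1}/u_i|\ge\exp(3^{-l-1}\chi\ell_{i+1})$, where $\ell_{i+1}$ is the length of $I_{i+1}$. Hence these concatenations form an expanding class, and it contains the $(l+1)$-branches.

Every periodic orbit has $T_{n+1}=\emptyset$. So each piece of a periodic orbit is contained in a piece from one of these finitely many classes. Therefore $\|DH_a^j(z)\|\ge C^{-1}e^{\chi'j}$ for all periodic $z$ and all $j\ge0$. In particular no cycle is attracting.

The estimate passes to the closure $J^*$ of the saddle points. As the Jacobian is a constant of modulus less than one, the ratio of the singular values of $DH_a^j$ grows uniformly exponentially on $J^*$. This implies a dominated splitting~\cite{BG}. Its upper bundle is uniformly expanded, so its lower bundle is uniformly contracted. Finally, R.~Dujardin~\cite{Du} proved that a H\'enon map is hyperbolic as soon as $J^*$ is a hyperbolic set.
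\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Choose $\rho_0$ so that $r=\rho_0r_0$. Let $b=\be^2$ with $0<|\be|<\rho_0\be_0$, and let $\NN_b$ be the slice of $\NN$ at $\be$. Since $\rho_0\le r^\nu$, Corollary~\ref{density}$(i)$ gives $(i)$. By Lemmas~\ref{null} and~\ref{hyp}, in every slice with $\be\ne0$ the points of $G$ that do not give a map in $\HH_0$ have zero area. So $(ii)$ follows from Corollary~\ref{density}$(ii)$, together with Fubini's theorem for the statement in $\C^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By~\cite{Ly,AM}, almost every $c\in[-2,1/4]$ is either hyperbolic or slowly recurrent and Collet--Eckmann. Take a compact set of hyperbolic parameters that contains all of them except a set of length less than $\vep/3$. For $c$ in this set, $H_{c,b}$ is hyperbolic for all small $b\neq0$, uniformly in $c$; see~\cite{FS,HO}. These parameters are interior points of $\HH$.

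By Vitali's covering theorem, the slowly recurrent Collet--Eckmann parameters are covered, up to length $\vep/3$, by finitely many disjoint intervals $(c_0-r,c_0+r)$ to which Theorem~\ref{local} applies with $r^\nu<\vep/10$. For small $b$, the corresponding sets $\NN_b$ meet the real line in total length less than $\vep/3$. The theorem follows.
\end{proof}

\begin{Rem}
We have not shown that the exceptional set in Theorem~\ref{main} has length zero for a fixed $b$, since a parameter is discarded as soon as it has one central return. Nor have we shown that the hyperbolic maps obtained in Theorem~\ref{local} are conjugate to the full shift on their Julia sets.
\end{Rem}

\begin{Rem}
Slow recurrence of $c_0$ is used only in Lemma~\ref{free}. It would be interesting to know whether the promotion technique of~\cite{ABC2} can remove it from Theorem~\ref{local}.
\end{Rem}

\end{document}
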